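\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\AS}{\mathcal{A}}
\newcommand{\OS}{\mathcal{O}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\Ab}{\mathrm{Ab}}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}
\DeclareMathOperator{\trop}{trop}
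\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\MP}{MP}

\title{A Weyl--Lelong theorem on Berkovich spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a normal Berkovich space without boundary, of any dimension, over an algebraically closed non-trivially valued field. We prove that a $(0,0)$-current $T$ in the sense of Chambert-Loir and Ducros which is locally bounded above and satisfies $d'd''T\geq 0$ is represented by a unique upper semi-continuous function that is subharmonic along all curves, and conversely. This removes both the continuity and the dimension hypothesis from Wanner's comparison theorem. The upper bound is automatic for all $X$ if and only if the residue field is algebraic over a finite field. As an application, continuous psh functions are stable under arbitrary pullback.
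\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a complex manifold, plurisubharmonicity can be defined in two ways. One may ask that an upper semi-continuous function be subharmonic along every holomorphic curve, or that a distribution $T$ satisfy $dd^cT\geq0$. A basic theorem of pluripotential theory says that every such distribution is represented by exactly one such function (see \cite{Lel}, and \cite{Dem} for singular spaces). It contains Weyl's lemma for pluriharmonic functions.

Both definitions have non-archimedean analogues. Thuillier \cite{Thu} introduced subharmonic functions on Berkovich curves, and Gubler and Rabinoff \cite{GR} call a function \emph{classically psh} if it is subharmonic along all curves. Chambert-Loir and Ducros \cite{CLD12} introduced forms and currents, and called a continuous function $f$ \emph{psh} if $d'd''[f]$ is positive. Wanner \cite{Wan} compared the two notions on smooth curves: subharmonic functions are psh, and continuous psh functions are subharmonic.

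In higher dimension, the comparison results that we know of concern piecewise linear functions and their limits. For formal metrics, Gubler and K\"unnemann \cite{GK} proved that being psh on all curves is equivalent to semipositivity, and to being psh after every pullback. They point out that it is unclear whether psh functions are stable under pullback. Piecewise linear functions are semipositive if and only if they are classically psh \cite{GR}, and uniform limits of semipositive formal metrics have positive curvature current \cite{GJR}. A different definition, through regularization, is used in \cite{CLD25} and in the work of Wu \cite{Wu} and Fang, Han and Xia \cite{FHX} on the envelope conjecture. Here, psh always refers to the positivity of a current.

In this paper, we prove the full analogue of the complex theorem. There is no restriction on the dimension or on the characteristic, the space need not be algebraic or smooth, and the current is not assumed to come from a function. As in \cite{Wan}, the ground field $K$ is algebraically closed and non-trivially valued. Let $X$ be a reduced $K$-analytic space without boundary of pure dimension $n$.

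Section \ref{sec:cl} recalls classically psh functions and introduces \emph{generic curves}, the fibres of maps to $\G_m^{n-1}$ over Gauss points. Section \ref{sec:forms} recalls forms and currents. A $(0,0)$-current $T$ is called \emph{psh} if $d'd''T$ is positive. It is \emph{locally bounded above} if locally there is a constant $c$ with $T(\omega)\leq c\int\omega$ for all positive $(n,n)$-forms $\omega$. For a function $f$, we put
\[
f_{\mathrm{ess}}(x):=\inf\{c\in\R\mid f\leq c\text{ almost everywhere near }x\},
\]
where ``almost everywhere'' refers to the measures of all $(n,n)$-forms.

In Section \ref{sec:mp}, we characterize classically psh functions on normal spaces by a maximum principle on affinoid domains over $K$ (Theorem \ref{thm:MP}). Section \ref{sec:comp} contains the comparison. We begin with the following direction.

\begin{thm}\label{thm1}
Let $X$ be normal and let $u$ be a classically psh function which is not identically $-\infty$ on any connected component. Then $u$ is locally integrable, the current $[u]$ is psh and locally bounded above, and $u=u_{\mathrm{ess}}$.
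\end{thm}

Our main result is the converse. Let $\nu\colon X'\to X$ be the normalization. A locally integrable function $u$ on $X'$ defines the current $[u](\omega)=\int_{X'}u\,\nu^*\omega$ on $X$.

\begin{thm}\label{thm2}
The map $u\mapsto[u]$ is a bijection from the set of classically psh functions on $X'$ which are not identically $-\infty$ on any connected component onto the set of psh currents on $X$ which are locally bounded above.
\end{thm}

For the proof, we show that a psh current $T$ has a convex density on each cell of a tropical chart, and no singular part. The limits of these densities at an Abhyankar point $x$ form a tropical fan cycle. We slice this cycle by a generic curve through $x$ and apply the Riemann--Roch theorem on the residue curve. It follows that the cycle is a multiple of the local tropical variety, and the factor is the value $u(x)$. Moving along generic curves, we then verify the maximum principle of Section \ref{sec:mp}.

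In Section \ref{sec:appl}, we determine when the upper bound is needed. On a complex manifold it is automatic. Here the answer depends on the residue field $\widetilde K$.

\begin{thm}\label{thm3}
If $\widetilde K$ is algebraic over a finite field, then every psh current on a normal space $X$ is locally bounded above. Otherwise, some elliptic curve over $K$ carries a current $T$ with $d'd''T=0$ which is not locally bounded above.
\end{thm}

Over $\mathbb C_p$, for instance, the complex theorem thus holds without any change. Finally, we return to functions. Following \cite{Wan}, a function $f\colon X\to[-\infty,\infty)$ is \emph{psh} if it is upper semi-continuous and locally integrable and $[f]$ is psh. The characteristic function of a point is psh, so continuity cannot simply be deleted from Wanner's theorem. The exact substitute is the condition $f=f_{\mathrm{ess}}$.

\begin{cor}\label{cor4}
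\begin{enumerate}
\item If $X$ is normal and $f$ is psh, then $f_{\mathrm{ess}}$ is classically psh and equal to $f$ almost everywhere. The function $f$ itself is classically psh if and only if $f=f_{\mathrm{ess}}$.
\item For arbitrary $X$, a continuous function $f\colon X\to\R$ is psh if and only if it is classically psh.
\item Continuous psh functions are stable under pullback by any morphism of reduced equidimensional analytic spaces without boundary.
\end{enumerate}
\end{cor}

\subsection*{Terminology}
The field $K$ is algebraically closed and complete for a non-trivial non-archimedean absolute value. A \emph{space} is a separated, reduced, equidimensional $K$-analytic space without boundary \cite{Ber90,Ber93}, and $X$ is a space of dimension $n\geq1$. We write $\A^m$ and $\G_m^m$ also for their analytifications. Zariski closed subsets carry the reduced structure. For excellence, normalization and the behaviour of normality under extension of $K$, see \cite{Duc09}. Subharmonic functions may be identically $-\infty$ on a connected component.

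\section{Preliminaries on classically psh functions}\label{sec:cl}

We use the structure theory of curves \cite{Duc24} and Thuillier's potential theory, for which \cite[\S2]{Wan} is a convenient summary. As there, his piecewise affine functions are called \emph{lisse}, and $dd^c$ is the sum of the outgoing slopes. A \emph{finite subgraph} of a smooth curve is a finite union of segments with endpoints of type II or III.

On a connected smooth curve, a subharmonic function $u\not\equiv-\infty$ is finite and continuous on finite subgraphs. On an open annulus, it is convex along the skeleton and at most equal to its composition with the retraction. Let $\zeta_\rho$ be the Gauss point of the disc of radius $\rho$ around $0$. A subharmonic function on a disc satisfies $u(0)=\lim_{\rho\to0}u(\zeta_\rho)$. This formula also extends a subharmonic function which is bounded above from the punctured disc to the disc.

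\begin{defn}
An upper semi-continuous function $u\colon Z\to[-\infty,\infty)$ on a $K$-analytic space $Z$ is \emph{classically psh} if its pullback is subharmonic under every morphism $C\to Z_{K'}$, where $K'/K$ is a complete algebraically closed extension and $C$ is a smooth $K'$-analytic curve.
\end{defn}

This is equivalent to \cite[Definition 4.1]{GR}, since subharmonicity can be tested after extension of the ground field. The class contains $\log|h|$ for every analytic function $h$. It is stable under pullback, sums, positive multiples and finite maxima. We need the two maximum principles of \cite{GR}.

\begin{prop}[Gubler--Rabinoff]\label{prop:GR}
A classically psh function on an affinoid space $V$ attains its maximum on the Shilov boundary $\Gamma(V)$. A classically psh function on $X$ with a local maximum at $x$ is constant near $x$.
\end{prop}

For a tuple $F=(F_1,\dots,F_r)$ of invertible functions, put $\trop_F:=(\log|F_i|)_i$. For $p\in\R^r$, let $\eta_p\in\G_m^r$ be the Gauss point of polyradius $(e^{p_i})_i$.

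\begin{defn}
A tuple $g$ is \emph{independent} at $x$ if $g(x)=\eta_p$ for some $p$. A point is \emph{Abhyankar} if some $n$-tuple is independent at it, and $X^{\Ab}$ is the set of these points. The \emph{skeleton} $S_F$ is the set of points at which some $n$ entries of $F$ are independent.
\end{defn}

Independence is a closed condition. It means that the graded reductions \cite{Tem} of the $g_i(x)$ are algebraically independent. An independent tuple at an Abhyankar point can be extended to an independent $n$-tuple by functions on any given affinoid neighbourhood. Abhyankar points are dense, and they lie in no nowhere dense Zariski closed subset. In particular, they are smooth points of $X$.

Let $f$ be an $n$-tuple. At $x\in S_f$, the morphism $f$ to $\G_m^n$ is finite and flat of some degree $\deg_x(f)$ \cite[\S2.4]{CLD12}. In particular, the fibres of $\trop_f$ on $S_f$ are discrete. For a function $w$ on $S_f$, we put
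\[
\Tr_f(w)(p):=\sum_{x\in f^{-1}(\eta_p)}\deg_x(f)\,w(x)
\]
whenever the sum is finite. If $w$ is continuous with compact support, then so is $\Tr_f(w)$.

\begin{defn}
A \emph{generic curve} is a fibre $Y=g^{-1}(\eta_q)$, where $g$ is an $(n-1)$-tuple of invertible functions on an open subset of $X$ and $q\in\R^{n-1}$.
\end{defn}

This is a curve without boundary over $L=\HH(\eta_q)$, and $Y\cap X^{\Ab}$ is its set of points of type II or III. Let $\overline Y$ be the normalization of the base change of $Y$ to a completed algebraic closure of $L$. It is a smooth curve on which the Galois group of $L$ acts. If $X$ is normal, then $Y$ is normal, because the maps $\OS_{X,y}\to\OS_{Y,y}$ are regular \cite[Theorem 6.3.7]{Duc18}. In that case $Y$ is geometrically unibranch, and so it is the topological quotient of $\overline Y$ by the Galois group.

We view functions on $Y$ as functions on $\overline Y$, and finite subgraphs of $Y$ are images of those of $\overline Y$. For an affinoid domain $W\subset Y$ with preimage $\overline W$, we write $\partial W$ for the image of the boundary of $\overline W$. For $x\in Y\cap X^{\Ab}$, a \emph{direction at $x$} is a tangent direction $v$ of $\overline Y$ at one of the finitely many points above $x$, and $d_v$ denotes the outgoing slope. A \emph{branch at $x$} is a Galois orbit of directions. It is a finite set.

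\begin{lem}\label{lem:RR}
Let $x\in Y\cap X^{\Ab}$.
\begin{enumerate}
\item For every branch $b$ at $x$, there is $h_b\in\OS_{X,x}^\times$ such that $\log|h_b|$ has positive slope along $b$ and non-positive slope along all other branches.
\item Let $w$ be a Galois invariant real function on the directions at $x$ with $\sum_vw(v)\,d_v\log|h|=0$ for all $h\in\OS_{X,x}^\times$. Then $w$ is constant in each of the following cases: $w$ is bounded above; $x$ is of type III; $\widetilde L$ is algebraic over a finite field.
\end{enumerate}
\end{lem}

\begin{proof}
If $x$ is of type III, there are two branches, and some $\log|h|$ has opposite non-zero slopes along them. Both claims follow.

Otherwise, let $\widetilde C$ be the residue curve at a point $\bar x$ above $x$, and let $\gamma$ be its genus. Its closed points are the directions at $\bar x$, and every branch contains one of them. Let $\tilde h\neq0$ be a rational function on $\widetilde C$. For a suitable finite Galois extension $L'/L$, some element of $\HH(x)\otimes_LL'$ has reduction $\tilde h$ at $\bar x$ and reduction $1$ at the other points above $x$. Approximate its norm by $h\in\OS_{X,x}^\times$. For $v$ in a branch $b$, we get
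\[
d_v\log|h|=-\frac{[L':L]}{|b|}\sum_{v'\in b\cap\widetilde C}\operatorname{ord}_{v'}(\tilde h).
\]
For (i), take $\tilde h$ with its only pole in $b$ and with a zero outside $b$.

In (ii), the formula shows that $w$ vanishes on the principal divisors of $\widetilde C$. If $\widetilde L$ is algebraic over a finite field, every divisor $[v]-[v']$ is torsion, so $w$ is constant. Now let $w\leq c$. By Riemann--Roch, $N[v]$ is equivalent to $(N-\gamma)[v']$ plus an effective divisor of degree $\gamma$. Hence $Nw(v)\leq(N-\gamma)w(v')+\gamma c$ for all $N$, which gives $w(v)\leq w(v')$ for all $v,v'$.
\end{proof}

\begin{defn}
An \emph{inner domain} is a rational domain $V=\{|f_j|\leq r_j|f_0|\}$ of an affinoid domain $\MM(A)\subset X$ which lies in the interior of $\MM(A)$. A \emph{presentation} of $V$ is a finite family of analytic functions $h_j$ on a neighbourhood of $V$ and of numbers $r_j>0$ such that $V=\{|h_j|\leq r_j\}$ in this neighbourhood.
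\end{defn}

For example, $h_j=f_j/f_0$ gives a presentation. Replacing $r_j$ by $e^\varepsilon r_j$, we obtain for small $\varepsilon>0$ inner domains $V_\varepsilon$ which form a basis of neighbourhoods of $V$. The Shilov boundary $\Gamma(V)$ is a finite set of Abhyankar points. Conversely, every $x\in X^{\Ab}$ is the only Shilov point of some inner domain; apply \cite[\S4]{Poi} to a strictly affinoid inner neighbourhood of $x$.

\begin{lem}\label{lem:chain}
Let $(h_j,r_j)$ be a presentation of an inner domain $V$. Let $\Gamma$ be the set of $y\in V$ such that $h_J(y)=\eta_{\log r_J}$ for some set $J$ of $n$ indices.
\begin{enumerate}
\item Let $w\colon V\cap X^{\Ab}\to[-\infty,\infty)$. Assume that $w\leq\max_{\partial W}w$ on $W\cap X^{\Ab}$ whenever $Y$ is a generic curve and $W=V\cap Y$ is affinoid. Then for every $y\in V\cap X^{\Ab}$ there is $y'\in\Gamma$ with $w(y')\geq w(y)$.
\item We have $\Gamma=\Gamma(V)$.
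\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose that $h_J(y)=\eta_{\log r_J}$ with $|J|<n$; we start with $J=\emptyset$. Extend $h_J$ by elements of $A$ to an $(n-1)$-tuple $g$ which is independent at $y$, and let $Y$ be the fibre of $g$ through $y$. Then $W=V\cap Y$ is affinoid, and there is $y'\in\partial W$ with $w(y')\geq w(y)$. For some $j$, we have $|h_j(y')|=r_j$ and $|h_j|$ is not constant near a point of $\overline Y$ above $y'$. Then $(g,h_j)$ is independent at $y'$. So we may replace $(y,J)$ by $(y',J\cup\{j\})$, and we reach $\Gamma$ after at most $n$ steps.

(ii) At $y\in\Gamma$, there are $n$ independent functions which attain their supremum norm on $V$. Hence $y$ maps to a generic point of the graded reduction of $V$, and $y\in\Gamma(V)$ by \cite[Proposition 3.3]{Tem}. By (i) for $w=\log|h|$, every $h\in\OS(V)$ attains its supremum norm on $\Gamma$. This gives the other inclusion.
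\end{proof}

In particular, the accumulation points of $\Gamma(V_\varepsilon)$ for $\varepsilon\to0$ lie in $\Gamma(V)$.

\section{Preliminaries on forms and currents}\label{sec:forms}

Our references are \cite{CLD12} and \cite{Gub}. A smooth form on $X$ is locally the pullback $F^*\alpha$ of a superform $\alpha$ of Lagerberg \cite{Lag} under a map $\trop_F$. It only depends on the restriction of $\alpha$ to the image of $\trop_F$, which is locally polyhedral of dimension at most $n$. There are smooth partitions of unity, and $C_c^\infty$ is dense in $C_c^0$.

For a linear map $\ell\colon\R^r\to\R^m$, put
\[
\vol_\ell:=d'\ell_1\wedge d''\ell_1\wedge\dots\wedge d'\ell_m\wedge d''\ell_m .
\]
For a tuple $g$ of invertible functions, $\vol_g$ is the same product formed with the functions $\log|g_i|$. If $\ell$ is integral, then $F^\ell$ denotes the tuple of monomials in $F$ with $\trop_{F^\ell}=\ell\circ\trop_F$.

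\begin{lem}\label{lem:linalg}
Let $\mathcal L$ be a Zariski dense set of linear maps $\R^s\to\R^m$. Every $(m,m)$-superform on $\R^s$ with polynomial coefficients is a finite sum $\sum_i\ell_i^*\gamma_i+\gamma'$, where $\ell_i\in\mathcal L$, the $\gamma_i$ have polynomial coefficients, and $\gamma'$ restricts to zero on every linear subspace of dimension at most $m$. The decomposition can be chosen to respect the degree of homogeneous coefficients.
\end{lem}

\begin{proof}
The forms with homogeneous coefficients of degree $k$ on a Euclidean space $E$ make up the Euclidean space $\operatorname{Sym}^kE^*\otimes\Lambda^mE^*\otimes\Lambda^mE^*$. The adjoint of the pullback by $\ell$ is the pullback by the transpose $\ell^t$. So a form orthogonal to all $\ell^*\gamma$ with $\ell\in\mathcal L$ is killed by $(\ell^t)^*$ for all $\ell\in\mathcal L$, and hence for all $\ell$.
\end{proof}

It follows that every $\omega\in\AS^{n,n}_c(X)$ is a finite sum of forms $\chi\vol_f$, where $\chi$ is smooth with compact support in the domain of the $n$-tuple $f$. Similarly, for $\chi\in C_c^\infty(X)$ we can write
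\begin{equation}\label{eq:ddchi}
d'd''\chi=\sum\nolimits_i\chi_i\vol_{h_i}
\end{equation}
with single invertible functions $h_i$, since the Hessian is symmetric.

\begin{defn}
A \emph{chart} $(U,F,\Omega)$ consists of an open subset $U\subset X$, a tuple $F$ of invertible functions on $U$ and an open box $\Omega\subset\R^r$ with $r\geq n$, such that $\trop_F\colon U\to\Omega$ is proper with image $|\CC|\cap\Omega$ for a finite complex $\CC$ of polytopes with rational slopes.
\end{defn}

Every point $x$ has arbitrarily small charts whose tuple extends a given one. Indeed, finitely many conditions $a_i<|h_i|<b_i$ with $a_i>0$ define arbitrarily small neighbourhoods of $x$, because a function vanishing at $x$ may be changed by a small constant. For a cell $\sigma$, let $\LL_\sigma$ be its linear space and $N_\sigma=\LL_\sigma\cap\Z^r$.

\begin{prop}[Chambert-Loir--Ducros]\label{prop:int}
\begin{enumerate}
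\item In a chart, after subdividing $\CC$, there are weights $m_\sigma>0$ on the $n$-cells such that $\int F^*\alpha=\sum_\sigma m_\sigma\int_\sigma\alpha$ for all $\alpha\in\AS_c^{n,n}(\Omega)$.
\item An $(n,n)$-form $F^*\alpha$ is supported in $S_F$. For an $n$-tuple $f$, the Radon measure of $\vol_f$ is given by
\begin{equation}\label{eq:int}
\int w\vol_f=\int_{\R^n}\Tr_f(w)(p)\,dp .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
See \cite[\S\S2.4, 3.2, 3.5, 3.7]{CLD12} and \cite[\S7]{Gub}. Formula \eqref{eq:int} restates the definition of the weights as degrees over the skeleton of $\G_m^n$.
\end{proof}

By decreasing limits, \eqref{eq:int} holds for upper semi-continuous $w$ with compact support. It shows that the measure of $\vol_f$ has support exactly $S_f$. Since degrees of finite flat maps are preserved by base change, it also gives Fubini's formula
\begin{equation}\label{eq:fubini}
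\int_X w\,\vol_g\wedge\vol_h=\int_{\R^{n-1}}\Big(\int_{g^{-1}(\eta_q)}w\,\vol_h\Big)dq .
\end{equation}
The integral over a generic curve $Y$ is the integral over $\overline Y$, each component being counted with its multiplicity in the base change of $Y$. On $\overline Y$, the measure of $d'd''\chi$ is the second derivative of $\chi$ along the edges of a finite subgraph, and the outgoing slopes of $\chi$ add up to zero at every point.

A form of bidegree $(n,n)$ or $(n-1,n-1)$ is \emph{positive} if it is locally given by a superform whose restriction to every cell is pointwise a non-negative combination of forms $\vol_\ell$.

\begin{defn}
A \emph{current} is a continuous linear functional $T$ on $\AS_c^{n,n}(X)$. It is \emph{psh} if $T(d'd''\beta)\geq0$ for all positive $\beta\in\AS^{n-1,n-1}_c(X)$. We write $T\leq c$ on $U$ if $T(\omega)\leq c\int\omega$ for all positive $\omega\in\AS_c^{n,n}(U)$.
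\end{defn}

Of the continuity condition in \cite{CLD12}, we only use that $T_F\colon\alpha\mapsto T(F^*\alpha)$ is a supercurrent on $\Omega$ in every chart. We identify a constant $c$ with the current $[c]$.

\section{A characterization by the maximum principle}\label{sec:mp}

\begin{defn}
Let $X^{\Ab}\subset E\subset X$. A function $w\colon E\to[-\infty,\infty)$ \emph{satisfies the maximum principle} on an inner domain $V$ if
\begin{equation}\label{eq:MP}
\sup_{V\cap E}\,(w+\lambda\log|h|)=\max_{\Gamma(V)}\,(w+\lambda\log|h|)
\end{equation}
for all $\lambda>0$ and $h\in\OS(V)$. We denote by $\MP(X)$ the set of upper semi-continuous functions $u\colon X\to[-\infty,\infty)$ with the following property. Every point has an affinoid neighbourhood $\MM(A)$ and an open neighbourhood $U\subset\MM(A)$ such that $u$ satisfies the maximum principle on all rational domains of $\MM(A)$ contained in $U$.
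\end{defn}

By density, it is enough to test \eqref{eq:MP} for $h\in A[1/f_0]$. Since rational domains are transitive, $\MM(A)$ may be replaced by any smaller rational neighbourhood. Hence $\MP$ is a sheaf.

\begin{Thm}\label{thm:MP}
If $X$ is normal, then $\MP(X)$ is the set of classically psh functions on $X$.
\end{Thm}

One inclusion is Proposition \ref{prop:GR}. We prove the other one after some lemmas.

\begin{lem}\label{lem:reg}
Assume that $w\colon E\to[-\infty,\infty)$ satisfies the maximum principle on all inner domains. Put $w^*(x):=\inf_U\sup_{U\cap E}w$, where $U$ runs over the neighbourhoods of $x$.
\begin{enumerate}
\item We have $w^*\in\MP(X)$.
\item If $w$ is continuous on the finite subgraphs of all generic curves, then $w^*=w$ on $X^{\Ab}$.
\end{enumerate}
The assumption holds if $E=X\setminus Z$ for a nowhere dense Zariski closed subset $Z$, and $w$ is classically psh on $E$ and locally bounded above on $X$.
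\end{lem}

\begin{proof}
The function $w$ is bounded above on inner domains, so $w^*<\infty$. On an inner domain $V$, we have
\begin{equation}\label{eq:Veps}
w^*+\lambda\log|h|\leq\max_{\Gamma(V_\varepsilon)}(w+\lambda\log|h|).
\end{equation}
Letting $\varepsilon\to0$ and using upper semi-continuity of $w^*$, we get (i).

For (ii), choose $V$ with $\Gamma(V)=\{x\}$. Consider the points of the sets $\Gamma(V_\varepsilon)$, $0\leq\varepsilon\leq\varepsilon_0$, which belong to a fixed index set, say $J=\{1,\dots,n\}$. They all lie in one generic curve, a fibre of $(h_1/h_n,\dots,h_{n-1}/h_n)$. In this curve, they lie in a compact part of the skeleton of $h_n$, hence in a finite subgraph. They tend to $x$ for $\varepsilon\to0$, so \eqref{eq:Veps} gives $w^*(x)\leq w(x)$.

For the last claim, let $y\in V\setminus Z$. Choose $h_0\in A$ vanishing on $Z$ with $|h_0|\leq1$ and $h_0(y)\neq0$. Apply Proposition \ref{prop:GR} to $w+\lambda\log|h|+\varepsilon\log|h_0|$ on $V\cap\{|h_0|\geq\delta\}$. By Lemma \ref{lem:chain}, a Shilov point of this domain lies in $\Gamma(V)$ or satisfies $|h_0|=\delta$. Now let $\delta\to0$ and then $\varepsilon\to0$.
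\end{proof}

\begin{lem}\label{lem:hyp}
Let $n\geq2$ and let $Z=\{t=0\}$ be a hypersurface of pure dimension $n-1$. If $u\in\MP(X)$, then $u|_Z\in\MP(Z)$.
\end{lem}

\begin{proof}
We may assume $t\in A$. A rational domain $V\subset U\cap Z$ of $\MM(A)\cap Z$ is given by $f_0,\dots,f_N\in A$ without common zero on $Z$. For small $\delta$, the set $V^\delta=\{|t|\leq\delta,\ |f_j|\leq r_j|f_0|\}$ is a rational domain of $\MM(A)$ contained in $U$. By Lemma \ref{lem:chain}, each of its Shilov points satisfies $h_J(y)=\eta_{\log r_J}$ for some $n-1$ of the functions $h_j=f_j/f_0$. Hence the accumulation points of $\Gamma(V^\delta)$ for $\delta\to0$ lie in $\Gamma(V)$. We conclude by upper semi-continuity.
\end{proof}

\begin{lem}\label{lem:curve}
If $X$ is a smooth curve, then every $u\in\MP(X)$ is subharmonic.
\end{lem}

\begin{proof}
Since $\max(u,-k)\in\MP(X)$ decreases to $u$, we may assume that $u$ is bounded below. First let $X$ be open in $\A^1$. A connected strictly affinoid domain $W$ is a closed disc minus finitely many open discs, so it is rational. A harmonic function on $W$ is a uniform limit of functions $c+\frac1N\log|h|$ with $h\in\OS(W)^\times$. The claim follows in this case.

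In general, it remains to consider a point $x$ of type II. It has arbitrarily small neighbourhoods $O$ such that $O\setminus\{x\}$ is a disjoint union of open discs and finitely many open annuli $O_v$, one for each direction $v$. We know that $u$ is subharmonic on each $O_v$. Let $x_{v,s}$ be the point at small distance $s$ from $x$ in direction $v$. By convexity and upper semi-continuity,
\[
s_v:=\lim_{s\to0}\frac{u(x_{v,s})-u(x)}{s}\in[-\infty,\infty)
\]
exists, and $u\leq u(x)$ on $O_v$ if $O_v$ is a disc.

We claim that $\sum_{v\in B}s_v\geq0$ for every finite set $B$ containing the directions of the annuli. If not, choose $t_v\in\Q$ with $s_v+t_v<0$ for $v\in B$ and $\sum_Bt_v>0$. By Riemann--Roch on the residue curve, there are $N\geq1$ and $h\in\OS_{X,x}^\times$ such that $\log|h|$ has slope $Nt_v$ along $v\in B$ and non-positive slopes otherwise. Put $w=u+\frac1N\log|h|$. On a small rational neighbourhood $V$ of $x$, we have $w<w(x)$ on $O_v$ for $v\in B$, and $w\leq w(x)$ everywhere. Choose a non-zero analytic function $h'$ on $O$ with a zero in each of the finitely many discs $O_v$, $v\notin B$, which meet $\Gamma(V)$. Then $|h'|<|h'(x)|$ on these discs. For small rational $\varepsilon>0$, the function $w+\varepsilon\log|h'|$ is therefore larger at $x$ than on $\Gamma(V)$. This contradicts \eqref{eq:MP}.

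Now let $H$ be harmonic near $x$ and assume that $u-H$ has a local maximum at $x$. Then $s_v\leq d_vH$ for all $v$, and the claim forces equality. By convexity, $u-H$ takes its maximal value at the points $x_{v,s}$ for small $s$. Hence it is constant on each $O_v$, provided that $O$ is small. So for a harmonic function $H$ on a connected strictly affinoid domain $W$, the set where $u-H$ is maximal is closed, and it is open away from $\partial W$. It therefore meets $\partial W$.
\end{proof}

The next lemma is the key to extension of the ground field.

\begin{lem}\label{lem:Kpoints}
If $u\in\MP(X)$, then $\sup_Uu=\sup_{U(K)}u$ for every open subset $U\subset X$.
\end{lem}

\begin{proof}
Let $x\in U$ and $u(x)>c$. We look for a $K$-point of $U$ with $u>c$. By \eqref{eq:MP}, we may assume that $x$ is Abhyankar.

First let $X$ be open in $\A^1$. Then $u$ is subharmonic, and we may assume that $x$ is of type II. All but finitely many directions at $x$ are open discs $D\subset U$. The slope of $u$ into $D$ is $-dd^cu(D)$, and these slopes have a finite sum. Fix $s>0$ in $\log|K^\times|$ and choose $D$ with slope at least $-\varepsilon/2$. By convexity, $u\geq u(x)-s\varepsilon/2$ at a type II point of $D$ at distance $s$ from $x$. Repeat this with $\varepsilon/4,\varepsilon/8,\dots$. The resulting nested discs shrink to a $K$-point, at which $u\geq u(x)-s\varepsilon$ by upper semi-continuity.

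In general, we use induction on $n$. We may assume that $U$ is smooth and connected, that $U\subset\MM(A)$ is as in the definition of $\MP(X)$, and that some $t\in A$ is independent at $x$. Choose a rational neighbourhood $V\subset U$ of $x$. The fibre of $t$ through $x$ has dimension $n-1$, so its tropicalizations have dimension at most $n-1$. After a small change of the radii of $V$, Lemma \ref{lem:chain} shows that $t(x)\notin t(\Gamma(V))$. Put
\[
\hat u(z):=\max_{V\cap t^{-1}(z)}u\qquad\text{for }z\in\A^1\setminus t(\Gamma(V)),
\]
with $\max\emptyset=-\infty$. This function is upper semi-continuous. Let $W$ be an inner domain of $\A^1\setminus t(\Gamma(V))$. By Lemma \ref{lem:chain}, every Shilov point of $V\cap t^{-1}(W)$ maps to $\Gamma(W)$, because it is not in $\Gamma(V)$. Thus $\hat u$ satisfies the maximum principle on $W$. By the first case, $\hat u(a)>c$ for some $a\in K$. So $u>c$ at a point of $U\cap\{t=a\}$. If $n=1$, this is a $K$-point. Otherwise, we apply Lemma \ref{lem:hyp} and the induction hypothesis.
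\end{proof}

\begin{lem}\label{lem:bc}
Let $K'/K$ be a complete algebraically closed extension. If $u\in\MP(X)$, then its pullback lies in $\MP(X_{K'})$.
\end{lem}

\begin{proof}
Take $U\subset\MM(A)$ as in the definition. Let $V'=\{|f_j|\leq r_j|f_0|\}$ be a rational domain of $\MM(A)_{K'}$ contained in $U_{K'}$. By approximation, we may assume that the $f_j$ lie in $A\otimes_KK'$, and that the function $h$ in \eqref{eq:MP} lies in $(A\otimes_KK')[1/f_0]$. Only finitely many elements $a_1,\dots,a_m\in K'$ occur. Replacing them by variables, we view $f_j$ and $h$ as functions on $\MM(A)\times\A^m$.

Let $s\in\A^m$ be the image of $(a_1,\dots,a_m)$. Let $V_{s',\varepsilon}$ be the subset $\{|f_j|\leq e^\varepsilon r_j|f_0|\}$ of the fibre over $s'\in\A^m$. Then $V'$ is the base change of $V_{s,0}$ from $\HH(s)$ to $K'$. By compactness, $V_{s',\varepsilon}$ lies over $U$ and avoids $\{f_0=0\}$ for $(s',\varepsilon)$ near $(s,0)$. If moreover $s'$ is a $K$-point, it is a rational domain of $\MM(A)$ contained in $U$.

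Put $w=u+\lambda\log|h|$ and let $y\in V_{s,0}$. The projection $U\times\A^m\to U$ is smooth, hence open. By Lemma \ref{lem:Kpoints}, there is a net of $K$-points $y_i=(x_i,s_i)$ converging to $y$ with $\liminf w(y_i)\geq w(y)$. We have $y_i\in V_{s_i,\varepsilon_i}$ with $\varepsilon_i\to0$. So there are $z_i\in\Gamma(V_{s_i,\varepsilon_i})$ with $w(z_i)\geq w(y_i)$. After passing to a subnet, the $z_i$ belong to one index set $J$ in Lemma \ref{lem:chain} and converge to a point $z\in V_{s,0}$. Then $w(z)\geq w(y)$.

The Gauss point of polyradius $r$ in the fibre of $\A^n\times\A^m$ over $s'$ depends continuously on $(r,s')$. Hence $(f_j/f_0)_{j\in J}$ maps $z$ to the Gauss point of polyradius $r_J$ over $\HH(s)$. We can lift $z$ to a point of $V'$ above the corresponding Gauss point over $K'$. This lift lies in $\Gamma(V')$, which proves \eqref{eq:MP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MP}]
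Let $u\in\MP(X)$. By Lemma \ref{lem:bc}, it is enough to show that $u\circ\varphi$ is subharmonic for a non-constant morphism $\varphi\colon C\to X$ from a connected smooth curve over $K$. By Lemma \ref{lem:curve}, we may assume $n\geq2$.

\step{1}{Reduction to an inequality at $K$-points.}
The morphism $\varphi$ is finite at every point $z\in C$ \cite[Corollary 3.1.10]{Ber93}. So it maps a neighbourhood of $z$ into a Zariski closed curve in an affinoid neighbourhood of $\varphi(z)$. By prime avoidance, this curve lies in a curve $Z=\{t_1=\dots=t_{n-1}=0\}$, where each equation lowers the dimension by one. By Lemmas \ref{lem:hyp} and \ref{lem:curve}, $u$ is subharmonic on the smooth locus of $Z$. Hence $u\circ\varphi$ is subharmonic outside a discrete set of $K$-points.

We may therefore assume that $C$ is a disc and that $u\circ\varphi$ is subharmonic on $C\setminus\{0\}$. Put $x=\varphi(0)$ and
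\[
c(\varphi):=\lim_{\rho\to0}u(\varphi(\zeta_\rho))\leq u(x).
\]
It remains to prove that $u(x)\leq c(\varphi)$. Note that $c(\varphi)$ only depends on the irreducible curve germ at $x$ which is parametrized by $\varphi$.

\step{2}{The case of a smooth point $x$.}
We may assume that $X$ is an open polydisc. After shrinking $C$, the image of the derivative $\varphi'\colon C\to\A^n$ lies in a compact set without Abhyankar points. So there are arbitrarily small $a\in K^n$ such that $\varphi_a(z)=\varphi(z)+az$ is an immersion at all $K$-points. Near such a point, the curve $Z$ in Step 1 can be chosen smooth. Hence $u\circ\varphi_a$ is subharmonic on $C$, and $u(x)\leq u(\varphi_a(\zeta_\rho))$. For $a\to0$, upper semi-continuity gives $u(x)\leq u(\varphi(\zeta_\rho))$. This proves the theorem for smooth spaces.

\step{3}{Curves in a surface through a singular point $x$.}
Here we use the classical argument that psh functions are constant on the fibres of a resolution (compare \cite{Dem}, and \cite{Wu,FHX} in the non-archimedean case). It suffices to resolve surfaces, which is possible in every characteristic.

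Call a germ at $x$ \emph{good} if it is not contained in $\Sing X$. Let $S$ be a good irreducible surface germ. Represent it in an affinoid neighbourhood of $x$ and choose a resolution $\pi\colon S'\to S$ \cite{Lip}. The ring $\OS_{S,x}$ is an excellent henselian domain, so $\pi^{-1}(x)$ is connected. By Step 2, $u\circ\pi$ is classically psh outside $\pi^{-1}(\Sing X)$. By Lemma \ref{lem:reg} and Step 2, this restriction extends to a classically psh function $u'\leq u\circ\pi$ near $\pi^{-1}(x)$. Subharmonic functions on projective curves are constant, so $u'$ has a constant value $c_S$ on $\pi^{-1}(x)$.

Every irreducible curve germ $\varphi$ in $S$ is the image of a curve germ through a point of $\pi^{-1}(x)$. It follows that $c(\varphi)\geq c_S$, with equality if $\varphi$ is good.

\step{4}{Conclusion.}
Let $\varphi_1,\varphi_2$ be good curve germs. Since $\dim\Sing X\leq n-2$, prime avoidance gives $n-2$ functions which vanish on both germs and cut out a surface germ meeting $\Sing X$ only in $x$. The completion of $\OS_{X,x}$ is a domain. By Grothendieck's connectedness theorem \cite[XIII, Th\'eor\`eme 2.1]{SGA2}, the punctured spectrum of the surface germ is connected. So any two of its irreducible components are linked by a chain of components meeting along good curves. By Step 3, $c(\varphi_1)=c(\varphi_2)$. Call this common value $c_0$. Every irreducible curve germ lies in a good irreducible surface germ, so $c(\varphi)\geq c_0$ for all $\varphi$.

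Finally, choose $n-1$ functions which cut out a curve $Z$ through $x$ whose irreducible germs $\varphi_i$ are all good. We have $u|_Z\in\MP(Z)$ by Lemma \ref{lem:hyp}. The maximum principle on small neighbourhoods of $x$ in $Z$ gives $u(x)\leq\max_iu(\varphi_i(\zeta_\rho))$ for all small $\rho$. Hence $u(x)\leq c_0$.
\end{proof}

\section{Comparison of the two notions of plurisubharmonicity}\label{sec:comp}

Until the proof of Theorem \ref{thm2} at the end of this section, $X$ is normal.

\subsection{Classically psh functions define psh currents}

Let $u$ be as in Theorem \ref{thm1}, which follows from the next two propositions. Note that $[u]$ is locally bounded above because $u$ is. We use the case of curves in the following form. If $u$ is finite on $X^{\Ab}$, then
\begin{equation}\label{eq:wanner}
\int_Yu\,d'd''\chi\geq0
\end{equation}
for every generic curve $Y$ and every smooth $\chi\geq0$ with compact support on $Y$. This is \cite[Theorem 1]{Wan} on $\overline Y$, which is locally isomorphic to an open subset of a smooth projective curve.

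\begin{prop}\label{prop:cont}
The function $u$ is finite on $X^{\Ab}$ and continuous on every skeleton $S_F$. In particular, it is locally integrable. Moreover, $u=u_{\mathrm{ess}}$.
\end{prop}

\begin{proof}
We may assume that $X$ is connected. Put $w=0$ where $u>-\infty$, and $w=-1$ elsewhere. Where $u\leq c$, we have $w=\sup_k\max((u-c)/k,-1)$. Hence $w$ satisfies the maximum principle on all inner domains, and $w^*$ is classically psh by Lemma \ref{lem:reg} and Theorem \ref{thm:MP}. The set $\{w^*=0\}$ is non-empty and closed, and it is open by Proposition \ref{prop:GR}. So $w^*=0$. As $w$ is locally constant on the finite subgraphs of generic curves, Lemma \ref{lem:reg} gives $w=0$ on $X^{\Ab}$.

To prove continuity at $x\in S_F$, we may enlarge $F$ and work in a chart. Choose an integral linear map $\ell\colon\R^r\to\R^n$ which is injective on all cells through $\trop_F(x)$, and put $f=F^\ell$. On a small neighbourhood $U'$ of $x$, the map $\trop_f\colon U'\to\Omega'$ is proper for some box $\Omega'\subset\R^n$. For any $n$ entries $F_I$ of $F$, the form $N\vol_f-\vol_{F_I}$ is positive on $U'$ if $N$ is large. Hence $S_F\cap U'\subset S_f$.

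Let $\Theta=\Tr_f(u|_{U'})$. For fixed $q$, the function $t\mapsto\Theta(q,t)$ is continuous, since $u$ is continuous on the finite subgraphs of the fibre of $(f_1,\dots,f_{n-1})$ over $\eta_q$. It is convex by \eqref{eq:wanner}, applied to functions of $\log|f_n|$. The same holds for the other coordinates. So $\Theta$ is finite and separately convex, and hence continuous.

Near $p=\trop_f(x)$, the function $\Theta$ is a sum of local traces, one for each point of $f^{-1}(\eta_p)$, and each of them has constant degree. Since $u$ is upper semi-continuous, no term can jump up in the limit. As the sum is continuous, no term can jump down either. Thus $u|_{S_f}$ is continuous at $x$.

We have $u_{\mathrm{ess}}\leq u$ by upper semi-continuity. Suppose that $u\leq c$ almost everywhere on an open set $U$. Since $S_f$ is the support of the measure of $\vol_f$, continuity gives $u\leq c$ on $U\cap X^{\Ab}$. By Proposition \ref{prop:GR}, $u\leq c$ on $U$.
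\end{proof}

\begin{prop}\label{prop:pos}
The current $[u]$ is psh.
\end{prop}

\begin{proof}
Put $S(\beta)=\int u\,d'd''\beta$. By \eqref{eq:ddchi}, \eqref{eq:fubini} and \eqref{eq:wanner}, we have $S(\chi\vol_g)\geq0$ for every $(n-1)$-tuple $g$ and $\chi\geq0$. So $\chi\mapsto S(\chi\vol_g)$ is a positive Radon measure. For $n=1$ we are done. For $n\geq2$, a further argument is needed, because a superform which is positive on all cells need not be positive on $\R^r$.

By a partition of unity, it is enough to treat $\beta=\chi F^*\alpha$ in a chart $(U,F,\Omega)$, where $0\leq\chi\in C_c^\infty(U)$ and $\alpha$ is symmetric and positive on all cells. Let $E$ be the space of constant symmetric $(n-1,n-1)$-superforms on $\R^r$. Let $E_0$ be the subspace of those which vanish on all subspaces of dimension $n-1$. They also vanish on subspaces of dimension $n$, where every $(n-1)$-vector is decomposable. So $F^*E_0=0$. By Lemma \ref{lem:linalg}, $E$ is spanned by $E_0$ and the forms $\vol_\ell$ with $\ell$ integral. Hence there are a positive Radon measure $\mu$ on $U$ and linear forms $\lambda_y$ on $E/E_0$ with
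\[
S(\chi F^*\alpha)=\int\chi(y)\,\lambda_y\big(\alpha(\trop_F(y))\big)\,d\mu(y)
\]
for all symmetric $\alpha$. For almost all $y$, we have $P_y(\ell):=\lambda_y(\vol_\ell)\geq0$ for all $\ell$.

Let $\tau$ be a cell. Let $\ell=(\ell_1,\ell')$ be integral, with $\ell_1$ equal to a constant $a$ on $\tau$. Put $\psi_\varepsilon=((\ell_1-a)^2+\varepsilon^2)^{1/2}$. This is a convex function of $\ell_1$ whose second derivative on $\tau$ is $1/\varepsilon$. As in the Chern--Levine--Nirenberg inequality, we get
\[
\frac1\varepsilon\int_{\trop_F^{-1}(\tau)}\chi P_y(\ell)\,d\mu\leq S(\chi\,d'd''\psi_\varepsilon\wedge\vol_{\ell'})=S(\psi_\varepsilon\,d'd''\chi\wedge\vol_{\ell'}),
\]
where we omit $F^*$. The equality holds since both forms have the same $d'd''$. By \eqref{eq:ddchi}, the right hand side stays bounded for $\varepsilon\to0$. Hence, for almost all $y$ above $\tau$, we have $P_y(\ell)=0$ whenever $\ell_1$ vanishes on $\LL_\tau$.

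Now $P_y$ is symmetric in $\ell_1,\dots,\ell_{n-1}$, and it is a non-negative quadratic form in each of them. So it only depends on $\ell|_{\LL_\tau}$. If $\pi$ is a projection onto $\LL_\tau$, it follows that $\lambda_y(\gamma)=\lambda_y(\pi^*\gamma)$ for $\gamma=\vol_\ell$. Both sides vanish on $E_0$, so the equality holds on all of $E$. At a point of $\tau$, the form $\pi^*\alpha$ is a non-negative combination of forms $\vol_\ell$. Therefore $S(\beta)\geq0$.
\end{proof}

\subsection{Psh currents come from classically psh functions}

Let $T$ be a psh current on $X$. We do not assume an upper bound until it is needed.

\begin{lem}\label{lem:density}
In a chart $(U,F,\Omega)$, there are continuous convex functions $\phi_\sigma$ on the $n$-cells $\sigma\cap\Omega$ such that
\[
T_F(\alpha)=\sum_\sigma m_\sigma\int_\sigma\phi_\sigma\,\alpha\qquad\text{for all }\alpha\in\AS_c^{n,n}(\Omega).
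\]
For every $p\in|\CC|\cap\Omega$, the weights $m_\sigma\phi_\sigma(p)$ on the star of $p$ are balanced.
\end{lem}

\begin{proof}
Let $p\in|\CC|\cap\Omega$ and let $\ell\colon\R^r\to\R^n$ be an integral linear map which is injective on all cells through $p$. Let $\theta\geq0$ be a cut-off function with small support and equal to $1$ near $p$. If $\beta$ is supported close to $\ell(p)$, then $\theta\,d'd''\ell^*\beta=d'd''(\theta\ell^*\beta)$ on $|\CC|$. So the distribution $\ell_*(\theta T_F)$ has positive semi-definite Hessian near $\ell(p)$. It is therefore a convex function $\psi_\ell$ there.

Taking $p\in\relint\sigma$, we see that $T_F$ has a convex density $m_\sigma\phi_\sigma$ on $\relint\sigma\cap\Omega$. For arbitrary $p$, we get
\begin{equation}\label{eq:psi}
\psi_\ell(s)=\sum_{\sigma\ni p,\ s\in\ell(\sigma)}m_\sigma\,[\Z^n:\ell(N_\sigma)]\,\phi_\sigma\big((\ell|_\sigma)^{-1}(s)\big)
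\end{equation}
for $s$ near $\ell(p)$ and outside the images of the cells of smaller dimension. The left hand side is bounded, and each term on the right is bounded below by convexity. So $\phi_\sigma$ is bounded near $p$. By \cite[Theorem 10.3]{Roc}, it extends continuously to $\sigma\cap\Omega$.

Let $p$ lie in the relative interior of an $(n-1)$-cell $\tau$. Take $\ell=(t,y)$, where $t$ maps $N_\tau$ isomorphically onto $\Z^{n-1}$ and $y$ is a general linear form vanishing on $\LL_\tau$. Continuity of $\psi_\ell$ across $\ell(\tau)$ means that $\sum_{\sigma\supset\tau}m_\sigma\phi_\sigma(p)\,y(v_{\sigma/\tau})=0$, where $v_{\sigma/\tau}$ is the primitive normal vector. This is the balancing condition along $\tau$. It extends to all $p\in\tau\cap\Omega$ by continuity.

It remains to show that $R:=T_F-\sum m_\sigma\int_\sigma\phi_\sigma(\cdot)$ is zero. This supercurrent is supported on cells of dimension less than $n$, and it kills the forms which vanish on all cells. By \eqref{eq:psi}, we have $\ell_*(\theta R)=0$ near $\ell(p)$ for all $p$ and $\ell$ as above.

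Suppose that $R\neq0$. Choose $p\in\supp R$ in the relative interior of a cell $\tau$ of maximal possible dimension $k$. Choose integral affine coordinates $(t,y)\in\R^k\times\R^{r-k}$ centred at $p$ in which $\tau$ is given by $y=0$. Near $p$, the supercurrent $R$ has finite order and is supported on $\{y=0\}$. On the cells through $p$, every $(n,n)$-form is the product of $\vol_t$ with an $(n-k,n-k)$-form in the differentials of $y$. By Taylor expansion in $y$, it is enough to prove
\[
R\big(\theta\chi(t)\vol_t\wedge\gamma\big)=0
\]
for $\chi$ with small support and for finitely many forms $\gamma$ on $\R^{r-k}$ with polynomial coefficients.

Apply Lemma \ref{lem:linalg} to the integral maps $B\colon\R^{r-k}\to\R^{n-k}$ which are injective on all spaces $\LL_\sigma/\LL_\tau$. For $\gamma=B^*\gamma_0$, the vanishing follows from $\ell_*(\theta R)=0$ with $\ell=(t,By)$. The remainder $\gamma'$ gives a form which vanishes on all cells through $p$. Hence $R=0$ near $p$, a contradiction.
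\end{proof}

We now localize at a point $x\in X^{\Ab}$. Let $F$ be any tuple in $\OS_{X,x}^\times$ and $p=\trop_F(x)$. In a small compact neighbourhood of $x$, no other point of $S_F$ lies above $p$. If $\alpha$ is supported close to $p$, the restriction of $F^*\alpha$ to this neighbourhood thus has compact support close to $x$. Applying $T$ to it defines a germ $T_{x,F}$ of a supercurrent at $p$.

Extend $F$ to the tuple $F'$ of a small chart. Then $T_{x,F}$ is the push-forward of $\theta T_{F'}$ under the projection, for a cut-off function $\theta$ at $\trop_{F'}(x)$. By Lemma \ref{lem:density}, $T_{x,F}$ has continuous densities on the $n$-dimensional cones of a rational fan centred at $p$. Their values at $p$ define a weighted fan
\[
Z_{x,F}(T)\quad\text{in }\R^r .
\]
As the push-forward of a balanced fan, it is a tropical cycle with real weights \cite{AR}. The following properties are clear from the construction.
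\begin{itemize}
\item The cycle $Z_{x,F}(T)$ is linear in $T$, and $Z_{x,F^\ell}(T)=\ell_*Z_{x,F}(T)$ for every integral linear map $\ell$.
\item The cycle $Z_{x,F}(1)$ is effective, and its support contains that of $Z_{x,F}(T)$.
\item For an $n$-tuple $f$, we have $Z_{x,f}(1)=\deg_x(f)[\R^n]$ if $x\in S_f$, and $Z_{x,f}(1)=0$ otherwise.
\end{itemize}

\begin{defn}
We say that $T$ \emph{has the value} $u(x)\in\R$ at $x\in X^{\Ab}$ if $Z_{x,F}(T)=u(x)Z_{x,F}(1)$ for all $F$.
\end{defn}

\begin{prop}\label{prop:value}
The current $T$ has a value at $x\in X^{\Ab}$ in each of the following cases.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is $c\in\R$ such that all cycles $Z_{x,F}(T-c)$ have non-positive weights. This holds if $T\leq c$ near $x$.
\item The field $\widetilde K$ is algebraic over a finite field, and $\widetilde{\HH(x)}$ has transcendence degree at most one over $\widetilde K$.
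\end{enumerate}
\end{prop}

\begin{proof}
We first fix an $(n-1)$-tuple $g$ which is independent at $x$, and we let $Y$ be its fibre through $x$.

\step{1}{Slicing by $Y$.}
Let $F$ be a tuple with $g=F^\ell$ for some $\ell\colon\R^r\to\R^{n-1}$. We represent $Z_{x,F}(T)$ by weights $w_\sigma$ on the maximal cones of a pointed fan structure on $Z_{x,F}(1)$. The tropical intersection product
\[
\max(\ell_1,0)\cdots\max(\ell_{n-1},0)\cdot Z_{x,F}(T)
\]
is a balanced fan of dimension one \cite{AR}. It is the stable intersection with the fibre of $\ell$ over $0$. By the fan displacement rule \cite{FS}, a ray $\rho$ has weight
\begin{equation}\label{eq:displ}
W_\rho=\sum_\sigma w_\sigma\,[\Z^{n-1}:\ell(N_\sigma)].
\end{equation}
Here $\xi\in\R^{n-1}$ is a fixed generic vector, and the sum is over the maximal cones with $\sigma\cap\ker\ell=\rho$ and $\xi\in\ell(\sigma)$.

Let $\psi\colon\R^r\to\R$ be continuous, and linear with rational coefficients on the cones of a complete rational fan. Put
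\[
\Lambda_T(\psi):=\sum\nolimits_\rho W_\rho\,\psi(v_\rho),
\]
where $v_\rho$ is the primitive vector of $\rho$. By the projection formula, this number does not change if we enlarge $F$.

We claim that $\Lambda_T(\psi)$ only depends on the germ at $x$ of the function $\psi(\trop_F-p)$ on $Y$. Let $\sigma$ occur in \eqref{eq:displ}. Choose an entry $h$ of $F$ such that $\ell$ and the corresponding coordinate are jointly injective on $\sigma$. Let $Q$ be a compact neighbourhood of $x$. The image under $\trop_F$ of the measure of $\vol_{(g,h)}$ on $Q$ has positive density on $p+\sigma$ near $p$. So the compact set $\trop_F(Q\cap S_{(g,h)})$ contains $p+\varepsilon v_\rho$ for small $\varepsilon>0$. A point of $S_{(g,h)}$ above $p+\varepsilon v_\rho$ lies in $Y$, since $\ell(v_\rho)=0$. Hence $\psi(v_\rho)=0$ if the germ vanishes, and the claim follows by linearity.

\step{2}{The functional $\Lambda_T$ is a multiple of the sum of the slopes.}
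The germs in Step 1 vanish at $x$ and are determined by their slopes. For a branch $b$ at $x$, take $h_b$ from Lemma \ref{lem:RR}. A positive rational multiple $\psi_b$ of $\max(\log|h_b|-\log|h_b(x)|,0)$ has slope $1$ along $b$ and slope $0$ along the other branches. Put $w(v)=\Lambda_T(\psi_b)/|b|$ for $v\in b$. Then
\[
\Lambda_T(\psi)=\sum\nolimits_vw(v)\,d_v\psi
\]
for all $\psi$. By the balancing condition, $\Lambda_T$ vanishes on linear functions. So $\sum_vw(v)\,d_v\log|h|=0$ for all $h\in\OS_{X,x}^\times$.

We apply Lemma \ref{lem:RR}. For the current $-1$, we have $w\leq0$ by \eqref{eq:displ}, so its function $w$ is constant. In case (a), the same holds for $T-c$, and hence for $T$. In case (b), either $x$ is of type III in $Y$ or $\widetilde L$ is algebraic over $\widetilde K$, and again $w$ is constant. In particular, $\Lambda_T$ is a multiple of $\Lambda_1$ whenever $\Lambda_1\neq0$.

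\step{3}{Choice of $g$.}
Now let $F$ be any tuple with $x\in S_F$. For a maximal cone $\sigma$ of $Z_{x,F}(1)$, let $c_\sigma$ be the quotient of its weights in $Z_{x,F}(T)$ and in $Z_{x,F}(1)$. We show that $c_\sigma$ is independent of $\sigma$. If all maximal cones span the same linear space, both cycles are multiples of this space, and we are done. Otherwise, it is enough to compare two cones with $\LL_\sigma\neq\LL_{\sigma'}$.

Choose rational vectors $v\in\relint\sigma\setminus\LL_{\sigma'}$ and $v'\in\relint\sigma'\setminus\LL_\sigma$. The images of $\LL_\sigma$ and $\LL_{\sigma'}$ in $\R^r/\langle v,v'\rangle$ have dimension $n-1$. So there is an integral map $\ell\colon\R^r\to\R^{n-1}$ which kills $v$ and $v'$ and is surjective on both spaces. Then $\ell(\sigma)=\ell(\sigma')=\R^{n-1}$. The tuple $g=F^\ell$ is independent at $x$, since $Z_{x,(g,h)}(1)\neq0$ for a suitable entry $h$ of $F$.

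In \eqref{eq:displ}, the ray through $v$ receives a contribution from $\sigma$ and from no other cone. Choose $\psi$ positive on this ray and zero on all other rays which occur. Then $\Lambda_T(\psi)=c_\sigma\Lambda_1(\psi)$ and $\Lambda_1(\psi)>0$. By Step 2, we get $\Lambda_T=c_\sigma\Lambda_1$. The same argument applies to $v'$, so $c_\sigma=c_{\sigma'}$. By compatibility with push-forward, this common value does not change if we enlarge $F$.
\end{proof}

We write $u(x)$ for the value of $T$ at $x$ whenever it exists.

\begin{lem}\label{lem:trace}
Let $f$ be an $n$-tuple of invertible functions on an open set $U$, and let $\chi\in C_c^\infty(U)$. There is a continuous function $\Theta$ on $\R^n$ with compact support such that
\[
T\big(\chi\cdot(a\circ\trop_f)\vol_f\big)=\int_{\R^n}a\,\Theta\,dp
\]
for all smooth $a$. If $T$ has a value at all points of $f^{-1}(\eta_p)$, then $\Theta(p)=\Tr_f(\chi u)(p)$.
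\end{lem}

\begin{proof}
For $a$ supported near $p$, the left hand side is a sum of contributions from the finitely many points $x\in f^{-1}(\eta_p)\cap\supp\chi$. Near $x$, write $\chi=\chi_0\circ\trop_F$ with $F$ extending $f$. The contribution of $x$ is the push-forward of $\chi_0T_{x,F}$. So our distribution has a density near $p$ which is continuous on each cone of a fan centred at $p$. Its limits at $p$ are the weights of $\sum_x\chi(x)Z_{x,f}(T)$. This is a cycle of dimension $n$ in $\R^n$, so it has a single weight $\Theta(p)$. The density thus has the essential limit $\Theta(p)$ at every $p$, and the claims follow.
\end{proof}

As in \cite{Wan}, we obtain the maximum principle on curves by testing against smooth approximations of Green functions.

\begin{prop}\label{prop:fibre}
Let $Y=g^{-1}(\eta_q)$ be a generic curve such that $T$ has a value at all points of $Y\cap X^{\Ab}$. Then $u$ is continuous on the finite subgraphs of $Y$. For every affinoid domain $W\subset Y$, every $h\in\OS(W)$ and $\lambda>0$, we have
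\[
u+\lambda\log|h|\leq\max_{\partial W}(u+\lambda\log|h|)\qquad\text{on }W\cap X^{\Ab}.
\]
\end{prop}

\begin{proof}
Let $b$ be a branch at $x\in Y\cap X^{\Ab}$, and put $f=(g,h_b)$. For $t$ slightly larger than $\log|h_b(x)|$, there is exactly one point $x_t$ near $x$ above $\eta_{(q,t)}$. It lies on the branch $b$, and $\deg_{x_t}(f)=\deg_x(f)$. Lemma \ref{lem:trace} for a cut-off function at $x$ gives $u(x_t)\to u(x)$. This proves the first claim.

Let $\chi\geq0$ be smooth with compact support in the domain of $g$. For every smooth $a\geq0$ on $\R^{n-1}$, the form $(a\circ\trop_g)\vol_g$ is closed and positive. Hence $T(d'd''\chi\wedge(a\circ\trop_g)\vol_g)\geq0$. Let $a$ tend to the Dirac measure at $q$. By \eqref{eq:ddchi} and Lemma \ref{lem:trace}, we obtain
\begin{equation}\label{eq:slice}
\int_Yu\,d'd''\chi\geq0 .
\end{equation}

Now let $y\in W\cap X^{\Ab}$ with $y\notin\partial W$. Let $G$ be the sum of the Green functions of $\overline W$ with poles at the $d$ points $\bar y$ above $y$. They are obtained by solving the Dirichlet problem on a skeleton (see \cite[Proposition 3.3.7]{Thu}). The function $G\geq0$ is lisse and vanishes outside $\overline W$. We have $dd^cG=\mu-\sum\delta_{\bar y}$ for a positive measure $\mu$ of mass $d$ on the boundary of $\overline W$. Since $G$ is Galois invariant and $Y$ is normal, $G$ is a function on $Y$.

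Near $x\in Y\cap X^{\Ab}$, the function $G-G(x)$ is a real linear combination of the functions $\psi_b$ from the proof of Proposition \ref{prop:value}. Near the other points of $Y$, it is constant. So we can cover $W$ by finitely many open subsets $U_i$ of the domain of $g$ such that $G=\Psi_i\circ\trop_{F_i}$ on $U_i\cap Y$, where $\Psi_i$ is a difference of convex piecewise affine functions. Replacing $\Psi_i$ by $\max(\Psi_i,0)$, we may assume $\Psi_i\geq0$. Choose $0\leq\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i=1$ on $W$. With smoothing kernels $\rho_\varepsilon\geq0$, put
\[
G_\varepsilon:=\sum\nolimits_i\chi_i\cdot(\Psi_i*\rho_\varepsilon)\circ\trop_{F_i}.
\]

These are non-negative smooth functions with compact support, and they converge uniformly to $G$ on $Y$. The measures $d'd''G_\varepsilon$ on $\overline Y$ are supported on a finite subgraph which is independent of $\varepsilon$. Their total variation is bounded, since $\Psi_i*\rho_\varepsilon$ is a difference of uniformly Lipschitz convex functions along each edge. For a smooth function $\theta$ on $\overline Y$, integration by parts gives
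\[
\int\theta\,d'd''G_\varepsilon=\int G_\varepsilon\,d'd''\theta\longrightarrow\int G\,d'd''\theta=\int\theta\,dd^cG .
\]
On the subgraph, $u$ is continuous and hence a uniform limit of smooth functions. So \eqref{eq:slice} implies $\int u\,dd^cG\geq0$. The multiplicities play no role here, because $G$ is supported on conjugate components. Thus $u(y)\leq\frac1d\int u\,d\mu$. The same inequality holds for $\log|h|$, and the second claim follows.
\end{proof}

\begin{prop}\label{prop:rep}
If $T$ has a value at every Abhyankar point, then $T=[u^*]$ for a classically psh function $u^*$ which is finite on $X^{\Ab}$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:fibre} and Lemma \ref{lem:chain}, the function $u\colon X^{\Ab}\to\R$ satisfies the maximum principle on all inner domains. It is continuous on the finite subgraphs of generic curves. By Lemma \ref{lem:reg} and Theorem \ref{thm:MP}, $u^*$ is classically psh and extends $u$. Lemma \ref{lem:trace} and \eqref{eq:int} give
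\[
T(\chi\vol_f)=\int_{\R^n}\Tr_f(\chi u)\,dp=\int u^*\chi\vol_f ,
\]
and these forms span $\AS_c^{n,n}(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Now $X$ is arbitrary. The normalization $\nu$ is finite, and $\nu^*$ preserves positivity. So the map is well defined by Theorem \ref{thm1}. The smooth locus $X_0$ of $X$ is an open subset of both $X$ and $X'$. Since $(n,n)$-forms are supported on Abhyankar points, the three spaces have the same compactly supported $(n,n)$-forms. Hence $[u]$ determines $u$ almost everywhere on $X'$, and injectivity follows from $u=u_{\mathrm{ess}}$.

Let $T$ be psh and locally bounded above. By Propositions \ref{prop:value} and \ref{prop:rep}, we have $T=[u]$ for a classically psh function $u$ on $X_0$. If $T\leq c$ on an open subset $U\subset X$, then $u\leq c$ almost everywhere on $U\cap X_0$, and hence everywhere on $U\cap X_0$. By Lemma \ref{lem:reg} and Theorem \ref{thm:MP}, $u$ extends to a classically psh function on $X'$.
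\end{proof}

\section{The upper bound and stability under pullback}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm3}]
In the first two steps, $\widetilde K$ is algebraic over a finite field and $T$ is a psh current on a normal space $X$.

\step{1}{The case of a countable value group.}
Call real numbers \emph{free} if they are $\Q$-linearly independent modulo $\log|K^\times|$. Let $E$ be the set of Abhyankar points $y$ such that $|\HH(y)^\times|/|K^\times|$ has rank at least $n-1$. By Proposition \ref{prop:value}(b), $T$ has a value at every point of $E$.

Every point of $X$ has an inner neighbourhood $V$ for which the numbers $\log r_j$ are free. We repeat the proof of Lemma \ref{lem:chain}(i), starting at $y\in V\cap E$. In each step, we extend $h_J$ to a tuple $g$ such that the numbers $\log|g_i(y)|$ are free. Then the generic curve $Y$ is defined over a field with residue field $\widetilde K$, and $Y\cap X^{\Ab}\subset E$. So Proposition \ref{prop:fibre} applies to $Y$, and the next point lies again in $E$. We conclude that $u\leq c:=\max_{\Gamma(V)}u$ on $V\cap E$.

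Consider an $n$-cell $\sigma$ of a chart contained in $V$. The points $p\in\relint\sigma\cap\Omega$ with $n$ free coordinates are dense in $\sigma\cap\Omega$, and all points above them lie in $E$. Near such a point $p$, the supercurrent $T_F$ is the sum of the germs $T_{y,F}$ for $y\in S_F$ above $p$. So $\phi_\sigma(p)$ is a weighted average of the values $u(y)$, and $\phi_\sigma\leq c$ by continuity. Hence condition (a) of Proposition \ref{prop:value} holds at all Abhyankar points in the interior of $V$. By Proposition \ref{prop:rep}, $T$ is locally bounded above.

\step{2}{The general case.}
We may assume that $X$ is given by finitely many strict inequalities in a strictly affinoid space. If $T$ is not locally bounded above, there are positive forms $\omega_k$ with support in a fixed compact set such that $T(\omega_k)>k\int\omega_k$ for all $k$.

The space $X$ and these forms are described by countably many convergent power series. So they come from a normal space $X_1$ over a complete, algebraically closed, non-trivially valued subfield $K_1$ which has a dense countable subfield. The map $\pi\colon X\to X_1$ is proper, and $\pi^*$ preserves positivity and integrals. Hence $\omega\mapsto T(\pi^*\omega)$ is a psh current on $X_1$ which is not locally bounded above. The value group of $K_1$ is countable, so this contradicts Step 1.

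\step{3}{The counterexample.}
We use the obstruction in the Picard group of a residue curve which is responsible for non-smooth harmonic functions \cite[Th\'eor\`eme 2.3.21]{Thu} and for the failure of Poincar\'e duality found by Jell \cite{Jel}.

If $\widetilde K$ is not algebraic over a finite field, there is an elliptic curve $\widetilde C$ over $\widetilde K$ with a point of infinite order. So there is a non-zero homomorphism $c\colon\widetilde C(\widetilde K)\to\R$. Let $X$ be the analytification of an elliptic curve with good reduction $\widetilde C$. It is the disjoint union of a point $x$ and of the residue discs $D_v$ for $v\in\widetilde C(\widetilde K)$. Put $w=c(v)$ on $D_v$ and $w(x)=0$. A finite subgraph meets only finitely many residue discs, so $w$ defines a current $T=[w]$.

For a smooth function $\chi$, integration by parts gives $\int_{D_v}d'd''\chi=-d_v\chi$, where the slope is taken at $x$. By the chain rule, $\sum_v(d_v\chi)[v]$ is a real linear combination of principal divisors on $\widetilde C$. Hence
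\[
T(d'd''\chi)=-\sum\nolimits_vc(v)\,d_v\chi=0 .
\]
On the other hand, $c$ is not bounded above, and every neighbourhood of $x$ meets every $D_v$. So $T$ is not bounded above near $x$.
\end{proof}

If $\widetilde K$ is algebraic over a finite field, we obtain Weyl's lemma as well. Let $T$ be a current on a normal space with $d'd''T=0$. Then $T=[u]$ and $-T=[u']$ for classically psh functions $u$ and $u'$, and $u+u'=0$ by uniqueness. Thus $T$ is given by a function which is pluriharmonic in the sense of \cite{GR}.

\begin{proof}[Proof of Corollary \ref{cor4}]
(i) Since $f$ is upper semi-continuous, $[f]$ is locally bounded above. By Theorem \ref{thm2}, $f$ agrees almost everywhere with a classically psh function $u$. Hence $f_{\mathrm{ess}}=u_{\mathrm{ess}}=u$. The last claim now follows from Theorem \ref{thm1}.

(ii) If $f$ is classically psh, then so is $f\circ\nu$, and $[f]=[f\circ\nu]$ is psh. Conversely, let $f$ be psh. By Theorem \ref{thm2}, $(f\circ\nu)_{\mathrm{ess}}$ is classically psh. It equals $f\circ\nu$, because $f$ is continuous and no non-empty open set is negligible.

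Let $C\to X_{K'}$ be a morphism from a smooth curve. It lifts to $X'_{K'}$ after a finite surjective morphism $C'\to C$ of smooth curves, so $f$ is subharmonic on $C'$. Harmonic functions pull back to harmonic functions, and the boundary of the preimage of an affinoid domain $W\subset C$ maps into $\partial W$. Hence $f$ is subharmonic on $C$.

(iii) This follows from (ii), since classically psh functions are stable under pullback.
\end{proof}

\begin{thebibliography}{CLD25}

\bibitem[AR]{AR} L.~Allermann and J.~Rau, \emph{First steps in tropical intersection theory}, Math. Z. 264 (2010).

\bibitem[Ber90]{Ber90} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, AMS, 1990.

\bibitem[Ber93]{Ber93} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[CLD12]{CLD12} A.~Chambert-Loir and A.~Ducros, \emph{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, arXiv:1204.6277, first version, 2012.

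\bibitem[CLD25]{CLD25} A.~Chambert-Loir and A.~Ducros, same title, arXiv:1204.6277, second version, 2025.

\bibitem[Dem]{Dem} J.-P.~Demailly, \emph{Mesures de Monge--Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France 19 (1985).

\bibitem[Duc09]{Duc09} A.~Ducros, \emph{Les espaces de Berkovich sont excellents}, Ann. Inst. Fourier 59 (2009).

\bibitem[Duc18]{Duc18} A.~Ducros, \emph{Families of Berkovich spaces}, Ast\'erisque 400 (2018).

\bibitem[Duc24]{Duc24} A.~Ducros, \emph{La structure des courbes analytiques}, arXiv:2405.10619.

\bibitem[FHX]{FHX} Y.~Fang, J.~Han and M.~Xia, \emph{The envelope property for unibranch projective varieties}, arXiv:2611.26301.

\bibitem[FS]{FS} W.~Fulton and B.~Sturmfels, \emph{Intersection theory on toric varieties}, Topology 36 (1997).

\bibitem[Gub]{Gub} W.~Gubler, \emph{Forms and currents on the analytification of an algebraic variety (after Chambert-Loir and Ducros)}, in: Nonarchimedean and Tropical Geometry, Springer, 2016.

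\bibitem[GJR]{GJR} W.~Gubler, P.~Jell and J.~Rabinoff, \emph{Forms on Berkovich spaces based on harmonic tropicalizations}, arXiv:2111.05741.

\bibitem[GK]{GK} W.~Gubler and K.~K\"unnemann, \emph{Positivity properties of metrics and delta-forms}, J. Reine Angew. Math. 752 (2019).

\bibitem[GR]{GR} W.~Gubler and J.~Rabinoff, \emph{Classically psh and pluriharmonic functions on Berkovich spaces}, arXiv:2506.13548.

\bibitem[Jel]{Jel} P.~Jell, \emph{Tropical Hodge numbers of non-archimedean curves}, Israel J. Math. 229 (2019).

\bibitem[Lag]{Lag} A.~Lagerberg, \emph{Super currents and tropical geometry}, Math. Z. 270 (2012).

\bibitem[Lel]{Lel} P.~Lelong, \emph{Fonctions plurisousharmoniques et formes diff\'erentielles positives}, Gordon and Breach, 1968.

\bibitem[Lip]{Lip} J.~Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978).

\bibitem[Poi]{Poi} J.~Poineau, \emph{Les espaces de Berkovich sont ang\'eliques}, Bull. Soc. Math. France 141 (2013).

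\bibitem[Roc]{Roc} R.~T.~Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Tem]{Tem} M.~Temkin, \emph{On local properties of non-Archimedean analytic spaces II}, Israel J. Math. 140 (2004).

\bibitem[Thu]{Thu} A.~Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne. Applications \`a la th\'eorie d'Arakelov}, thesis, Universit\'e de Rennes 1, 2005.

\bibitem[Wan]{Wan} V.~Wanner, \emph{Comparison of two notions of subharmonicity on non-archimedean curves}, Math. Z. 293 (2019), arXiv:1801.04713.

\bibitem[Wu]{Wu} L.~Wu, \emph{On the local theory of non-archimedean psh functions}, arXiv:2609.27610.

\end{thebibliography}

\end{document}
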